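\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\pr}{pr}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\title{Higher property (T) and actions on low dimensional complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the conjecture of Frączyk and Lowe that the higher Kazhdan property $(T_n)$ implies Farb's fixed point property $\FA_n$. It is true for $n\leq 2$ and false for every $n\geq 3$. We show that a group with property $(T_2)$ has a finite orbit in every action on a contractible $2$-complex. On the other hand, for every $n$ we construct a finitely generated group which has no cohomology with any unitary coefficients in degrees $1,\ldots,n$, and which acts cocompactly on a $3$-dimensional Euclidean building. For $n=3$ the group is finitely presented. This also disproves the $L^1$-vanishing conjecture of Bader, Bader, Bader and Sauer.

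More generally, we prove that for every $n$, every finitely presented group with property $(T_2)$ is a quotient of a group with property $(T_n)$. The main ingredient is a Kan--Thurston theorem which controls the cohomology of all unitary representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kazhdan's property (T) is a statement about Hilbert spaces, but its best known consequences are combinatorial. The finite quotients of a Kazhdan group are expanders, and every action of a Kazhdan group on a tree has a fixed point \cite{Wat}. By the Delorme--Guichardet theorem, property (T) is the vanishing of first cohomology with unitary coefficients. This suggests a hierarchy of stronger properties, studied in \cite{DGLT,BS1}. All groups acting in this paper are countable and discrete.

\begin{defn}
A group $\Gamma$ has \emph{property $[T_n]$} if $H^j(\Gamma,\cH)=0$ for $1\leq j\leq n$ and every unitary representation $\cH$ of $\Gamma$. It has \emph{property $(T_n)$} if this holds whenever $\cH^\Gamma=0$.
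\end{defn}

Both $(T_1)$ and $[T_1]$ are equivalent to property (T). Extending the work of Garland \cite{Gar}, Bader and Sauer \cite{BS1} proved that lattices in simple Lie groups of rank $r$ have property $(T_{r-1})$. Higher rank lattices also satisfy higher dimensional versions of the two consequences above, namely waist inequalities \cite{FL2} and fixed point theorems \cite{FL,BBBS}. The proofs use the ambient Lie group, and it has been an open question whether higher property (T) is the real cause. In this paper we show that it forces fixed points in dimension two, and that it forces neither fixed points in dimension three nor large waists in codimension four.

\subsection{Property $\FA_n$}
Following Farb \cite{Farb}, a group has \emph{property $\FA_n$} if each of its isometric simplicial actions on a complete ${\rm CAT}(0)$ complex of dimension at most $n$ has a fixed point. Frączyk and Lowe \cite{FL} proved $\FA_{\lfloor n/8\rfloor-1}$ for cocompact lattices in $\SL_n(\R)$, and proposed the conjecture that $(T_n)$ implies $\FA_n$.

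Bader, Bader, Bader and Sauer \cite{BBBS} then proved $\FA_{r-1}$ for lattices in simple Lie groups of rank $r$. They showed that if $H^j(\Gamma,L^1)=0$ for all $j\leq n$ and all isometric representations on $L^1$-spaces without invariant vectors, then every action of $\Gamma$ on a contractible $n$-complex has a finite orbit. They conjectured that $(T_n)$ implies this $L^1$-vanishing, which would give the conjecture of Frączyk and Lowe. To our knowledge, both conjectures were open for every $n\geq2$.

\begin{thm}\label{mt-two}
Let $\Gamma$ be a group with property $(T_2)$. Every simplicial action of $\Gamma$ on an acyclic simplicial complex of dimension at most $2$ has a finite orbit. In particular, $\Gamma$ has property $\FA_2$.
\end{thm}

\begin{thm}\label{mt-three}
For every $n$ there is a finitely generated group with property $[T_n]$ which acts cocompactly on the $3$-dimensional Bruhat--Tits building of $\SL_4(\Q_p)$. For $n=3$ the group can be chosen finitely presented.
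\end{thm}

The building is an unbounded ${\rm CAT}(0)$ complex, so these actions have no finite orbit. We obtain the following.

\begin{cor}
Property $(T_n)$ implies property $\FA_n$ if and only if $n\leq 2$. There is no $n$ for which $[T_n]$ implies $\FA_3$. The $L^1$-vanishing conjecture of \cite{BBBS} is false for every $n\geq 3$.
\end{cor}

\begin{rem}
Lattices in $F_4^{(-20)}$ have property $[T_3]$, see \cite{BS3}. Theorem \ref{mt-two} therefore gives a short proof that they have $\FA_2$. For cocompact lattices this was shown in \cite{FL} using sweepouts and volume contracting flows.
\end{rem}

\subsection{Quotients of higher Kazhdan groups}
Theorem \ref{mt-three} is a special case of the next result.

\begin{thm}\label{mt-quotient}
Let $Q$ be a finitely presented group with property $(T_2)$. For every $n$, the group $Q$ is a quotient of a finitely generated group with property $[T_n]$. It is also a quotient of a finitely presented group with property $[T_3]$.
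\end{thm}

Fixed point properties pass to quotients, whatever the class of spaces. So any fixed point property which follows from $[T_n]$, for some $n$, already holds for all finitely presented groups with $(T_2)$.

\begin{rem}
The hypothesis cannot be weakened to property (T). A cocompact lattice in $\SL_3(\Q_p)$ is Kazhdan, but by Theorem \ref{mt-two} it is not a quotient of any group with $(T_2)$.
\end{rem}

\subsection{A Kan--Thurston theorem for unitary cohomology}
Kan and Thurston \cite{KT} showed that every connected space $X$ has the cohomology of a group $\Gamma$ which surjects onto $\pi_1(X)$. Their theorem applies to coefficients pulled back from $\pi_1(X)$ and says nothing about the other representations of $\Gamma$. We show that these can be made to contribute nothing.

\begin{thm}\label{mt-KT}
Let $X$ be a connected countable CW complex with finitely generated fundamental group, and let $n\geq 1$. There are a finitely generated group $\Gamma$ and an epimorphism $\Gamma\to\pi_1(X)$, with kernel $N$, such that
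\[H^j(\Gamma,\cH)\cong H^j(X,\cH^N),\qquad 0\leq j\leq n,\]
for every unitary representation $\cH$ of $\Gamma$.
\end{thm}

\subsection{Spectral gaps and waists}
Bader and Sauer \cite{BS2} proved that the finite covers of a closed manifold with Kazhdan fundamental group satisfy a linear waist inequality in codimension two. One might hope that spectral gaps in higher degrees give waist inequalities in higher codimension. Such gaps were known not to imply coboundary expansion \cite{GW}. Our construction shows that they are even compatible with bounded waists.

\begin{thm}\label{mt-waist}
For every $n\geq 3$ there are a finite simplicial complex $K$, connected finite covers $K_i$ of unbounded degree, and constants $\lambda,C>0$ such that
\begin{enumerate}
\item the combinatorial Laplacians of $K_i$ in degrees $1,\ldots,n$ are bounded below by $\lambda$,
\item each $K_i$ admits a piecewise linear map to $\R^4$ all of whose fibers meet at most $C$ simplices.
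\end{enumerate}
\end{thm}

\subsection{Ideas of the proofs}
For \textbf{Theorem \ref{mt-two}} we must show that a $2$-cocycle with values in an integral permutation module is a coboundary. Property $(T_2)$ gives a primitive which is real and square summable. Its exponential is a circle valued $1$-cocycle, which twists the permutation representation into a new unitary representation. Property (T), applied to the new representation, makes the primitive integral.

For \textbf{Theorem \ref{mt-quotient}} we first solve the problem for spaces. The method used by Farber and Weinberger \cite{FW} and by Higson, Roe and Schick \cite{HRS} for the zero-in-the-spectrum problem yields a space with fundamental group $Q$ and no unitary cohomology in positive degrees. Theorem \ref{mt-KT} turns this space into a group.

The proof of \textbf{Theorem \ref{mt-KT}} contains the main new construction. A variant of the Rips construction \cite{Rips} gives an aspherical space $B$ and a fibration $B\to X$ whose fiber has finitely generated fundamental group. We take the fiber product over $X$ of a Cantor set of copies of $B$, and pass to the homotopy quotient by a Brin--Thompson group. The resulting space $X'$ fibers over $X$, and the fiber has no unitary cohomology in degrees $1,\ldots,n$. At the same time, the higher homotopy groups of $X'$ sit one degree lower than those of $X$. Starting from a Postnikov stage, we reach an aspherical space in finitely many steps.

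\subsection{Comments on finiteness properties}
For $n\geq 4$ we only obtain finitely generated groups. We do not know whether $(T_n)$ implies $\FA_n$ for groups of type $FP_\infty(\Q)$. We also leave open the case $n=2$ of the $L^1$-vanishing conjecture.

\subsection{Outline of the paper}
Section \ref{sec-back} collects background. In Section \ref{sec-two} we prove Theorem \ref{mt-two}, independently of the rest of the paper. Section \ref{sec-BT} proves an auxiliary vanishing statement for labelled Brin--Thompson groups. It is used in Section \ref{sec-KT} to prove Theorem \ref{mt-KT}. In Section \ref{sec-final} we prove Theorems \ref{mt-quotient}, \ref{mt-three} and \ref{mt-waist}.

\section{Background}\label{sec-back}

\subsection{Two sources of Kazhdan groups}
We use the following results. The groups $mV$ are recalled in Section \ref{sec-BT}.

\begin{thm}[\cite{Gar}, {\cite[Theorem 1]{BS3}}]\label{thm-garland}
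Lattices in $\SL_4(\Q_p)$ have property $[T_2]$.
\end{thm}

\begin{thm}[Sauer--Schesler {\cite[Theorem 1.1]{SS}}]\label{thm-SS}
There is $m_0\geq 1$ such that the Brin--Thompson group $mV$ has property (T) for all $m\geq m_0$.
\end{thm}

\subsection{Laplacians}
Let $K$ be a connected CW complex with fundamental group $Q$, and let $C^*Q$ be the maximal $C^*$-algebra. Suppose first that $K$ is finite, with $c_j$ cells of dimension $j$. The boundary maps of the universal cover are matrices over $\Z Q$, and $\Delta_j=\partial^*\partial+\partial\partial^*$ is a positive element of $M_{c_j}(C^*Q)$. Its kernel on $C^j(K,\cH)=\cH^{c_j}$ consists of the cocycles orthogonal to all coboundaries. The next lemma is standard, compare \cite{BN}.

\begin{lem}\label{lem-laplace}
Suppose that $K$ is countable with finite $j$-skeleton, and that $H^j(K,\cH)=0$ for all unitary representations $\cH$ of $Q$. Then the Laplacian $\Delta_j$ formed with a sufficiently large finite set of $(j+1)$-cells is invertible over $C^*Q$.
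\end{lem}
\begin{proof}
Adding the $(j+1)$-cells one at a time gives an increasing sequence of positive elements. If none is invertible, then by compactness some state of $M_{c_j}(C^*Q)$ vanishes on all of them. Its GNS representation has the form $\cH^{c_j}$, and the cyclic vector is a non-zero cocycle orthogonal to all coboundaries. This is a contradiction.
\end{proof}

\subsection{Products and fibrations}
If $\cH'\subset\cH$ is a closed invariant subspace, we regard cohomology with coefficients in $\cH'$ as a direct summand of cohomology with coefficients in $\cH$. The following is a variant of the product formula in \cite{BRS}.

\begin{lem}\label{lem-product}
Let $n\geq2$, let $G_0,G_1$ have property $[T_{n-1}]$, and let $c\in H^n(G_0\times G_1,\cH)$ with $\cH$ unitary. Then $c_i:=c|_{G_i}$ lies in $H^n(G_i,\cH^{G_{1-i}})$, and $c=\pr_0^*c_0+\pr_1^*c_1$.
\end{lem}
\begin{proof}
The class $c_0$ is fixed by $G_1$ acting on the coefficients, so it is annihilated by the Laplacian of a finite generating set of $G_1$. By property (T), this Laplacian is invertible on $(\cH^{G_1})^\perp$, and its inverse commutes with $G_0$. This proves the first claim for $c_0$, and $c_1$ is symmetric.

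The class $c-\pr_0^*c_0-\pr_1^*c_1$ vanishes on $G_1$. Since $H^q(G_1,\cH)=0$ for $0<q<n$, it is inflated from $H^n(G_0,\cH^{G_1})$. It also vanishes on $G_0$, so it is zero.
\end{proof}

We say that a connected space $X$ has \emph{property $[T_n]$} if $H^j(X,\cH)=0$ for $1\leq j\leq n$ and all unitary representations $\cH$ of $\pi_1(X)$.

\begin{lem}\label{lem-fibration}
Let $X'\to X$ be a fibration of connected spaces whose fiber is connected and has property $[T_n]$. Let $N$ be the kernel of the epimorphism $\pi_1(X')\to\pi_1(X)$. Then $H^j(X',\cH)\cong H^j(X,\cH^N)$ for $j\leq n$ and all unitary representations $\cH$ of $\pi_1(X')$.
\end{lem}
\begin{proof}
In the Serre spectral sequence, the rows $1,\ldots,n$ vanish and the bottom row is $H^*(X,\cH^N)$.
\end{proof}

\section{Actions on two dimensional complexes}\label{sec-two}

For a $\Gamma$-set $I$ we write $\Z[I]$ for the module of finitely supported functions $I\to\Z$. These are exactly the integer valued functions in $\ell^2(I)$.

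\begin{lem}\label{lem-integral}
Suppose that $\Gamma$ has property $(T_2)$ and that all orbits in $I$ are infinite. Then $H^j(\Gamma,\Z[I])=0$ for $j=0,1,2$.
\end{lem}
\begin{proof}
We use repeatedly that an invariant function on $I$ which has a limit at infinity is everywhere equal to that limit. In particular, $\Z[I]$ and $\ell^2(I)$ have no invariant vectors.

By $(T_1)$, a $1$-cocycle with values in $\Z[I]$ has the form $g\mapsto gf-f$ with $f\in\ell^2(I,\R)$. The function $e^{2\pi if}$ is invariant and tends to $1$. Hence $f\in\Z[I]$.

Let $c$ be a $2$-cocycle with values in $\Z[I]$. By $(T_2)$, there is $b\colon\Gamma\to\ell^2(I,\R)$ with
\[c(g,h)=g\,b(h)-b(gh)+b(g).\]
Put $u_g:=e^{2\pi i b(g)}$. Since $c$ is integral, $u_{gh}=u_g\cdot gu_h$. So $\rho(g)\xi:=u_g\cdot g\xi$ defines an action of $\Gamma$ on functions $I\to\mathbb C$. It is unitary on $\ell^2(I)$. It has no invariant vectors there, because $|\rho(g)\xi|=g|\xi|$.

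The map $g\mapsto\rho(g)1-1=u_g-1$ is a $1$-cocycle for $\rho$ with values in $\ell^2(I)$. By $(T_1)$ it is a coboundary, so there is a $\rho$-invariant function $\xi\in1+\ell^2(I)$. Its modulus is $\Gamma$-invariant and tends to $1$, hence $|\xi|=1$. Write $\xi=e^{2\pi if}$ with $|f|\leq\frac12$. Then $4|f|\leq|\xi-1|$, so $f\in\ell^2(I,\R)$. The identity $\rho(g)\xi=\xi$ says that
\[b'(g):=b(g)+gf-f\]
is integer valued. Thus $b'$ takes values in $\Z[I]$, and its coboundary is $c$.
\end{proof}

The deduction of the theorem parallels the argument with $L^1$-coefficients in \cite{BBBS}.

\begin{proof}[Proof of Theorem \ref{mt-two}]
Suppose that there is no finite orbit. After barycentric subdivision, the stabilizer of each simplex fixes it pointwise. The integral chain groups $C_j$ are then permutation modules with infinite orbits. The sequence
\[0\to C_2\to C_1\to C_0\to\Z\to0\]
is exact. Let $Z_0$ be the kernel of $C_0\to\Z$. By Lemma \ref{lem-integral}, the connecting maps
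\[\Z=H^0(\Gamma,\Z)\to H^1(\Gamma,Z_0)\to H^2(\Gamma,C_2)\]
are injective and the last group is zero. This is a contradiction. In a complete ${\rm CAT}(0)$ complex, the circumcenter of a finite orbit is a fixed point.
\end{proof}

\section{Labelled Brin--Thompson groups}\label{sec-BT}

Fix $m\geq1$ and a group $\Lambda$. Put $[m]=\{1,\ldots,m\}$ and $\cC=(\{0,1\}^{\mathbb N})^m$. For an $m$-tuple $w$ of finite binary words, let $\sigma_w\colon\cC\to\cC$ prefix $w_i$ to the $i$-th coordinate. Its image is called a \emph{brick}. For clopen sets $U,U'\subset\cC$, an \emph{admissible map} from $U$ to $U'$ is a bijection $U\times\Lambda\to U'\times\Lambda$ which is a finite union of maps of the form
\[(\sigma_wx,\mu)\mapsto(\sigma_{w'}x,\lambda\mu),\qquad x\in\cC,\ \mu\in\Lambda,\]
with $\lambda\in\Lambda$. The admissible maps from $\cC$ to itself form a group
\[G=mV(\Lambda)=C(\cC,\Lambda)\rtimes mV.\]
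Here $C(\cC,\Lambda)$ denotes the locally constant functions. The group $mV=mV(1)$ was introduced by Brin \cite{Brin} and is finitely presented \cite{FMWZ}. For labelled Thompson groups, see \cite{WWZZ}.

The only results of this section needed later are Lemma \ref{lem-generation}(2) and the following.

\begin{prop}\label{prop-BT}
If $\Lambda$ is finitely generated and $m\geq m_0+2n$, then $mV(\Lambda)$ has property $[T_n]$.
\end{prop}

\subsection{Generators and relations}
Write $G_U$ for the subgroup acting trivially over $U^c=\cC\setminus U$. For $\lambda\in\Lambda$, let $\lambda_U\in C(\cC,\Lambda)$ equal $\lambda$ on $U$ and $1$ elsewhere. We call a clopen subset of $Z$ \emph{proper} if it is neither empty nor all of $Z$.

Any two non-empty clopen sets can be partitioned into the same number of bricks. Hence $G_U\cong G$ for $U\neq\emptyset$. For the same reason, $G_Z$ is transitive on the proper clopen subsets of a clopen set $Z$, and every admissible map between two such subsets extends to an element of $G_Z$.

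\begin{lem}\label{lem-generation}
\begin{enumerate}
\item If $W,W'$ are proper clopen sets which intersect and cover $\cC$, then $G_W$ and $G_{W'}$ generate $G$.
\item Suppose that $\Lambda$ is finitely generated, and fix a proper clopen set $U_0$. The map $mV*\Lambda\to G$ sending $\lambda$ to $\lambda_{U_0}$ is onto, and its kernel is the normal closure of a finite set.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For every proper clopen subset $D$ of $W'$, some element of $G_{W'}$ takes $W^c$ to $D$, and so conjugates $G_W$ to $G_{D^c}$. The same holds with $W$ and $W'$ exchanged. So the subgroup they generate contains $G_U$ for all $U\neq\cC$. Any $g\in G$ agrees over a small brick with an element $g_1$ of such a $G_U$, and then $g_1^{-1}g$ lies in another one.

(2) The group $C(\cC,\Lambda)$ is the direct limit of the powers of $\Lambda$ indexed by clopen partitions. It is therefore generated by copies $\Lambda_U$ of $\Lambda$, one for each proper $U$, subject to two kinds of relations for disjoint $U,U'$. These are $[\Lambda_U,\Lambda_{U'}]=1$, and $\lambda_{U\cup U'}=\lambda_U\lambda_{U'}$ when $U\cup U'\neq\cC$. They need only be imposed on generators of $\Lambda$, and then they fall into finitely many $mV$-orbits. Finally, $(\ast_U\Lambda_U)\rtimes mV$ is obtained from $mV*\Lambda$ by making $\Lambda$ commute with the stabilizer of $U_0$. This stabilizer is isomorphic to $mV\times mV$, so it is finitely generated.
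\end{proof}

\subsection{Localized vectors}
Let $\cH$ be a unitary representation of $G$. For clopen $U$ put $\cH_U:=\cH^{G_{U^c}}$.

\begin{lem}\label{lem-orth}
Let $U,U'$ be disjoint non-empty clopen sets with $U\cup U'\neq\cC$, and let $P$ be the projection onto $\cH^G$. Then $\langle v,v'\rangle=\langle Pv,Pv'\rangle$ for all $v\in\cH_U$ and $v'\in\cH_{U'}$.
\end{lem}
\begin{proof}
We may assume $\cH^G=0$. Fix a finite set $S\subset G$ containing $1$, and an integer $k$. Orbits in $\cC$ are countable, so we can choose points $x_1,\ldots,x_k\notin U'$ in distinct orbits. Choose disjoint clopen neighborhoods $Z_i$ of the sets $Sx_i$. Then choose clopen neighborhoods $D_i$ of $x_i$ so small that $D_i$ is a proper subset of $\cC\setminus U'$, and $gD_i$ is a proper subset of $Z_i$ for all $g\in S$.

Take $h_i\in G_{\cC\setminus U'}$ with $h_iU=D_i$, and put $v_i:=h_iv$. Then $v_i\in\cH_{D_i}$ and $\langle v_i,v'\rangle=\langle v,v'\rangle$.

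Let $g\in S$. Choose $g_i\in G_{Z_i}$ which agrees with $g$ over $D_i$, so that $gv_i=g_iv_i$. For $j\neq i$, the element $g_i$ fixes $v_j$ and commutes with $g_j$. It therefore fixes $g_jv_j-v_j$, which makes this vector orthogonal to $g_iv_i-v_i$. So the average $\bar v=\frac1k\sum v_i$ satisfies
\[\|g\bar v-\bar v\|\leq 2\|v\|/\sqrt k\quad\text{for all }g\in S,\qquad \langle\bar v,v'\rangle=\langle v,v'\rangle.\]
As $S$ exhausts $G$ and $k\to\infty$, any weak cluster point of these averages is invariant, hence zero. Thus $\langle v,v'\rangle=0$.
\end{proof}

The next lemma is an analogue of Olshanski's multiplicativity for the infinite symmetric group \cite{Ols}. Commuting projections like those in Lemma \ref{lem-T} also appear in \cite{SS}.

Let $J\subset[m]$ be non-empty, and let $K\subset mV$ be the Brin--Thompson group of the coordinates in $J$. A \emph{$J$-cylinder} is a proper clopen set which depends only on these coordinates. For $g\in G$, let $T_g$ be the compression of $g$ to $\cH^K$. For $v\in\cH^K$, we have $T_gv=v$ if and only if $gv=v$.

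\begin{lem}\label{lem-mult}
Let $g\in G_U$ and $g'\in G_{U'}$, where $U,U'$ are $J$-cylinders. Then $T_g$ and $T_{g'}$ commute. If $U\cap U'=\emptyset$ and $U\cup U'\neq\cC$, then $T_gT_{g'}=T_{gg'}$.
\end{lem}
\begin{proof}
We start with the second claim. Let $v,v'\in\cH^K$. The vector $g^{-1}v$ is fixed by $K\cap G_{U^c}$, and $g'v'$ is fixed by $K\cap G_{\cC\setminus U'}$. Lemma \ref{lem-orth}, applied to the group $K$, gives
\[\langle gg'v',v\rangle=\langle g'v',g^{-1}v\rangle=\langle T_{g'}v',T_{g^{-1}}v\rangle=\langle T_gT_{g'}v',v\rangle.\]
In this position $g$ and $g'$ commute, so $T_g$ and $T_{g'}$ commute too. In general, we reach this position by conjugating $g$ and $g'$ separately by elements of $K$. This does not change $T_g$ or $T_{g'}$.
\end{proof}

\begin{lem}\label{lem-T}
If $\Lambda$ is finitely generated and $m\geq m_0$, then $G$ has property (T).
\end{lem}
\begin{proof}
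Take $J=[m]$, so that $K=mV$, and let $S$ be a finite generating set of $\Lambda$. For $s\in S$, the operator $T_s:=T_{s_U}$ does not depend on the proper clopen set $U$. Splitting $U$ in two and using Lemma \ref{lem-mult}, we get $T_s^2=T_s$. A contractive idempotent is an orthogonal projection. The projections $T_s$ commute, and their product is the projection onto $\cH^G$. If $\cH^G=0$, it follows that
\[\|v\|\leq\sum_{s\in S}\|v-T_sv\|\leq\sum_{s\in S}\|v-s_Uv\|\quad\text{for all }v\in\cH^K.\]
By Theorem \ref{thm-SS}, almost invariant vectors are close to $\cH^K$. Hence there are none.
\end{proof}

\subsection{Omitting coordinates}
For non-empty $J\subset[m]$, let $G(J)\cong|J|V(\Lambda)$ be the subgroup of elements which neither read nor change the coordinates outside $J$. We compare $G$ with these subgroups using the poset of Stein \cite{Stein}, in the form used in \cite{FMWZ}.

A \emph{chart} is an admissible map from $\cC$ onto a clopen set, up to precomposition with the elements $\lambda_\cC$. A \emph{frame} is a finite set of charts whose images partition $\cC$. To \emph{cut} a chart $e$ in direction $i$ is to replace it by $e\sigma_w$ and $e\sigma_{w'}$, where $w_i=0$, $w'_i=1$ and all other entries are empty. We write $x\leq_Jy$ if the frame $y$ is obtained from $x$ by cuts in directions from $J$, and we abbreviate $\leq_{[m]}$ to $\leq$. Let $Y_J$ be the order complex of $\leq_J$. The group $G$ acts on it by postcomposition.

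If $x\leq y$, then $y$ is described by one partition of $\cC$ into bricks for each chart of $x$. These partitions determine the set of directions used. Hence $Y_J\cap Y_{J'}=Y_{J\cap J'}$.

Two frames lying $\leq_J$-above a given frame have a common upper bound, obtained by cutting to a large uniform depth in all directions from $J$. So the components of $Y_J$ are directed, and therefore contractible. The group $G$ is transitive on the frames of each cardinality, so it is transitive on the components. An element $g$ preserves the component of $\{1\}$ exactly when $\{g\}$ and $\{1\}$ have a common upper bound, that is, when $g\in G(J)$. By Shapiro's lemma,
\begin{equation}\label{eq-shapiro}
H^*_G(Y_J,\cH)=H^*(G(J),\cH).
\end{equation}

\begin{lem}\label{lem-acyclic}
Let $2\leq r<m$ and $Y:=\bigcup_{i=1}^rY_{[m]\setminus\{i\}}$. Then $\tilde H_j(Y)=0$ for $j\leq r-2$.
\end{lem}
\begin{proof}
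Fix a frame $x$. If $z,z'\geq x$ and the partitions describing $z'$ refine those describing $z$, then $z\leq z'$. Indeed, cutting a brick either cuts its intersection with another brick or leaves that intersection whole. So the cuts leading from $x$ to $z'$ induce cuts leading from $z$ to $z'$.

For a set $A\subset x\times[m]$, let $x^A$ be the common refinement of the cuts $(e,i)\in A$. For $z>x$, let $A(z)$ be the non-empty set of cuts of $x$ which $z$ refines. By the first paragraph, $x^A\leq z$ if and only if $A\subset A(z)$.

Let $y>x$. The map $z\mapsto x^{A(z)}\leq z$ is order preserving. So the open interval $(x,y)$ is homotopy equivalent to its image
\[\{x^A\mid\emptyset\neq A\subset A(y),\ x^A\neq y\}.\]
If $x^{A(y)}\neq y$, this poset has a maximum and is contractible. Otherwise it is a sphere of dimension $|A(y)|-2$, and $|A(y)|$ is at least the number of directions used between $x$ and $y$.

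The contractible complex $Y_{[m]}$ is obtained from $Y$ by adding the closed intervals $[x,y]$ which use all the directions $1,\ldots,r$, in order of increasing $|y|-|x|$. Each is contractible and is attached along the suspension of $(x,y)$. This suspension is contractible or a homotopy sphere of dimension at least $r-1$. Hence $H_j(Y_{[m]},Y)=0$ for $j<r$, which proves the lemma.
\end{proof}

\begin{lem}\label{lem-commuting}
For $J\subset[m]$ containing $m$, let $P_J$ be the projection onto $\cH^{G(J)}$. Then $P_JP_{J'}=P_{J\cup J'}$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem-mult} with $K$ the Thompson group of the last coordinate. The operators $T_g$, for $g$ supported in an $\{m\}$-cylinder, generate a commutative von Neumann algebra on $\cH^K$. By Lemma \ref{lem-generation}(1), the group $G(J)$ is generated by elements of this kind. So $P_J$ belongs to this algebra, and the projections $P_J$ commute.

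It remains to see that $G(J)$ and $G(J')$ generate $G(J\cup J')$. Let $i,j,m$ be distinct elements of a set $J''\subset[m]$. Lemma \ref{lem-acyclic}, applied to $G(J'')$ with $r=2$, shows that the coset graph of $G(J''\setminus\{i\})$ and $G(J''\setminus\{j\})$ in $G(J'')$ is connected. So these two subgroups generate $G(J'')$. By induction, $G(J'')$ is generated by the groups $G(\{i,m\})$, $i\in J''$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-BT}}
The use of commuting copies of a Thompson-like group to kill its cohomology goes back to \cite{ST}, for $\ell^2$-coefficients.

\begin{lem}\label{lem-restriction}
Let $n,m\geq2$ and suppose that $G$ has property $[T_{n-1}]$. Then every $c\in H^n(G,\cH)$ restricts to zero on $L:=G([m]\setminus\{i\})$, for every $i$.
\end{lem}
\begin{proof}
We may assume that $G$ acts trivially on $\cH$, or else that $\cH^G=0$. For a binary word $w$, let $U_w$ be the set of points whose $i$-th coordinate begins with $w$. Each element of $L$ preserves $U_w$. Restricting it to $U_w$ gives a homomorphism $\iota_w\colon L\to G_{U_w}$, and $\iota_w(l)=\iota_{w0}(l)\iota_{w1}(l)$.

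Let $L$ act on $\cH_w:=\cH_{U_w}$ through $\iota_w$. The inclusions of $\cH_{w0}$ and $\cH_{w1}$ into $\cH_w$ are then equivariant. The class $c_w:=\iota_w^*c$ lies in $H^n(L,\cH_w)$. This is trivial for the empty word, and otherwise follows from Lemma \ref{lem-product} for $G_{U_w}\times G_{U_w^c}$. The same lemma for $G_{U_{w0}}\times G_{U_{w1}}$ gives
\begin{equation}\label{eq-additive}
c_w=c_{w0}+c_{w1}\quad\text{in }H^n(L,\cH_w).
\end{equation}

Let $w$ be non-empty. For $a=0,1$, choose $t_a\in G$ which on $U_w$ replaces the prefix $w$ by $wa$. It conjugates $\iota_w$ to $\iota_{wa}$, so it restricts to an $L$-equivariant isometry of $\cH_w$ onto $\cH_{wa}$. Inner automorphisms act trivially on $H^n(G,\cH)$, so $t_ac_w=c_{wa}$. By \eqref{eq-additive}, the $L$-equivariant operator $R:=t_0+t_1$ on $\cH_w$ satisfies $Rc_w=c_w$.

If $G$ acts trivially, then $R=2$ and $c_w=0$. If $\cH^G=0$, then $\cH_{w0}\perp\cH_{w1}$ by Lemma \ref{lem-orth}, so $R^*R=2$. Hence $(2-R^*)c_w=0$. Since $\|R^*\|\leq\sqrt2$, the operator $2-R^*$ has an equivariant inverse, and again $c_w=0$. Now \eqref{eq-additive} for the empty word gives $c|_L=0$.
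\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-BT}]
We argue by induction on $n$. The case $n=1$ is Lemma \ref{lem-T}. Let $n\geq2$ and $r:=n+2$, so that $r<m$. For $Y$ as in Lemma \ref{lem-acyclic} we have $H^n_G(Y,\cH)=H^n(G,\cH)$. By \eqref{eq-shapiro}, the Mayer--Vietoris spectral sequence of the cover defining $Y$ is
\[E_1^{p,q}=\bigoplus_{I\subset[r],\ |I|=p+1}H^q\big(G([m]\setminus I),\cH\big)\ \Longrightarrow\ H_G^{p+q}(Y,\cH).\]
If $p+q=n$ and $p,q\geq1$, then $m-p-1\geq m_0+2q$. So $E_1^{p,q}=0$ by induction.

Consider the row $q=0$, and put $J_0=[m]\setminus[r]$. By Lemma \ref{lem-commuting} there is a decomposition
\[\cH^{G(J_0)}=\bigoplus_{D\subset[r]}\mathcal K_D,\]
where $P_{J_0\cup\{i\}}$ acts on $\mathcal K_D$ as $0$ for $i\in D$ and as $1$ for $i\in[r]\setminus D$. By the same lemma, $\cH^{G([m]\setminus I)}=\bigoplus_{D\subset I}\mathcal K_D$. So the row is the sum over $D$ of the complexes of $\mathcal K_D$-valued cochains on the simplex $[r]$ which are supported on faces containing $D$. Such a complex has cohomology only in degree $0$ if $D=\emptyset$, and only in degree $r-1=n+1$ if $D=[r]$. Otherwise it is acyclic. Hence $E_2^{n,0}=0$.

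It follows that restriction embeds $H^n(G,\cH)$ into $E_1^{0,n}$. By induction $G$ has property $[T_{n-1}]$, so this restriction is zero by Lemma \ref{lem-restriction}.
\end{proof}

\section{Removing higher homotopy groups}\label{sec-KT}

In this section we prove Theorem \ref{mt-KT}. Fix $n$ and put $m=m_0+2n$. We pass freely between CW complexes and simplicial sets \cite{GJ}. All our spaces have countable homotopy groups, so they have countable models.

\subsection{Cantor powers}
For a simplicial set $F$, let $F^\cC$ be the simplicial set whose $k$-simplices are the locally constant maps from $\cC$ to the $k$-simplices of $F$. It is a direct limit of finite powers of $F$. So $F\mapsto F^\cC$ preserves Kan fibrations and weak equivalences, and $\pi_j(F^\cC)=C(\cC,\pi_j(F))$. Fix a contractible Kan complex $W$ with a free action of $mV$, and put
\[\Phi(F):=(F^\cC\times W)/mV.\]
If $F$ is connected, then $\Phi(F)$ is connected with fundamental group $mV(\pi_1(F))$. If $F$ is aspherical, then so is $\Phi(F)$.

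\begin{lem}\label{lem-Phi}
If $F$ is connected and $\Lambda=\pi_1(F)$ is finitely generated, then $\Phi(F)$ has property $[T_n]$.
\end{lem}
\begin{proof}
Let $\Lambda_\bullet$ be Kan's loop group of a countable reduced model of $F$. Each $\Lambda_p$ surjects onto $\Lambda$, compatibly with the simplicial structure, and $F$ is weakly equivalent to the diagonal of the bisimplicial set $p\mapsto B\Lambda_p$. So $\Phi(F)$ is weakly equivalent to the diagonal of $p\mapsto\Phi(B\Lambda_p)$. For a unitary representation $\cH$ of $mV(\Lambda)$ we get a spectral sequence
\[E_1^{p,q}=H^q(mV(\Lambda_p),\cH)\ \Longrightarrow\ H^{p+q}(\Phi(F),\cH).\]
The row $q=0$ is the constant cosimplicial group $\cH^{mV(\Lambda)}$. It has no cohomology in positive degrees.

Write $\Lambda_p$ as an increasing union of finitely generated subgroups $\Lambda_{p,k}$, each surjecting onto $\Lambda$. The inverse system $H^q(mV(\Lambda_{p,k}),\cH)$ is constant for $q=0$. It is zero for $1\leq q\leq n$ by Proposition \ref{prop-BT}. By the Milnor sequence, $E_1^{p,q}=0$ for $1\leq q\leq n$.
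\end{proof}

\subsection{A Rips construction for spaces}
The next lemma adapts \cite{Rips}. Its second part is a version of the 1-2-3 theorem of \cite{BBMS}.

\begin{lem}\label{lem-rips}
Let $X$ be a connected countable CW complex with finitely generated fundamental group.
\begin{enumerate}
\item There are an aspherical complex $B$ and a map $B\to X$ whose homotopy fiber $F$ is connected and has finitely generated fundamental group.
\item If $X$ has finite $3$-skeleton, then we can arrange that $\pi_1(F)\rtimes\pi_1(B)$ is finitely presented.
\end{enumerate}
\end{lem}
\begin{proof}
Up to homotopy, $X$ has one vertex and a finite set $S$ of edges, and its $2$-cells are attached along reduced words $r_1,r_2,\ldots$, possibly empty. Let $B$ be the complex of the presentation
\[E=\big\langle S,a,b\ \big|\ r_k=u_k(a,b),\quad sxs^{-1}=u_{s,x}(a,b)\ \text{ for }s\in S^{\pm1},\ x\in\{a,b\}\big\rangle.\]
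We take the words $u_k,u_{s,x}$ of the form $ab^{M}ab^{M+1}\cdots ab^{M+100}$, with disjoint ranges of exponents, and with $M$ large compared to the length of the left hand side. The presentation then satisfies $C'(1/6)$ and has no proper powers or repeated relators. So $B$ is aspherical \cite{LS}.

Attach discs $D_a,D_b$ to $B$ along $a$ and $b$. The boundary of the $2$-cell labelled $(s,x)$ has an evident null-homotopy through these discs. Together with the $2$-cell, this null-homotopy forms a sphere, along which we attach a $3$-cell. The $2$-cell labelled $(s,x)$ is a free face of this $3$-cell. Collapsing these pairs, and then contracting $D_a$ and $D_b$, gives a homotopy equivalence with the $2$-skeleton of $X$. We now attach the remaining cells of $X$. In this way we may assume that $X$ is obtained from $B$ by attaching $D_a,D_b$ and cells of dimension at least $3$.

The fiber $F$ is connected and $\Lambda:=\pi_1(F)=\pi_2(X,B)$. Let $\tilde a,\tilde b\in\Lambda$ be the classes of the two discs. By Whitehead's theorem \cite{Wh}, $\Lambda$ is the free crossed $E$-module on $\tilde a,\tilde b$, modulo one $E$-orbit of relations for each $3$-cell. In particular, it is generated by the $E$-translates of $\tilde a$ and $\tilde b$. In $\Lambda\rtimes E$ we have
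\begin{equation}\label{eq-rips}
s\tilde xs^{-1}=u_{s,x}(\tilde a,\tilde b),\qquad y\tilde xy^{-1}=\tilde y\tilde x\tilde y^{-1},\qquad s\in S^{\pm1},\ x,y\in\{a,b\}.
\end{equation}
The first relation comes from the $3$-cell labelled $(s,x)$, and the second is a Peiffer relation. They show that $\langle\tilde a,\tilde b\rangle$ is $E$-invariant, so it equals $\Lambda$. This proves (1).

If the original $X$ has finite $3$-skeleton, then $B$ is finite and there are finitely many $3$-cells. Let $E'$ be the quotient of $E*\langle\tilde a\rangle*\langle\tilde b\rangle$ by the relations \eqref{eq-rips}. It is finitely presented, and $\Lambda':=\langle\tilde a,\tilde b\rangle$ is normal in it. Let $\partial\colon E'\to E$ be the retraction with $\partial\tilde x=x$. For $\lambda\in\Lambda'$, conjugation by $\lambda$ and conjugation by $\partial\lambda$ agree on $\Lambda'$, because this holds for $\lambda=\tilde a,\tilde b$. So all the Peiffer relations hold in $E'$. Therefore $\Lambda\rtimes E$ is the quotient of $E'$ by one relation for each $3$-cell. This proves (2).
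\end{proof}

\subsection{Proof of Theorem \ref{mt-KT}}

\begin{prop}\label{prop-step}
Let $X$ be a connected countable CW complex with finitely generated fundamental group. Suppose that $\pi_j(X)=0$ for $j>d$, where $d\geq2$. There is a fibration $X'\to X$ such that
\begin{enumerate}
\item the fiber is connected and has property $[T_n]$,
\item $\pi_j(X')=0$ for $j>d-1$,
\item $\pi_1(X')$ is finitely generated, and it is finitely presented if $X$ has finite $3$-skeleton.
\end{enumerate}
\end{prop}
\begin{proof}
Represent the map of Lemma \ref{lem-rips} by a fibration of Kan complexes $B\to X$ with fiber $F$. Put $\Lambda=\pi_1(F)$ and $E=\pi_1(B)$. Let $X\to X^\cC$ be the inclusion of the constant maps, and define
\[Y:=B^\cC\times_{X^\cC}X,\qquad X':=(Y\times W)/mV.\]
The map $Y\to X$ is an $mV$-invariant fibration with fiber $F^\cC$. So $X'\to X$ is a fibration with fiber $\Phi(F)$, and (1) follows from Lemma \ref{lem-Phi}.

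Let $j\geq2$. Then $\pi_j(X')=\pi_j(Y)$. Since $B^\cC$ is aspherical, the exact sequence of the homotopy pullback $Y$ reads
\[C(\cC,\pi_{j+1}(X))\to\pi_j(Y)\to\pi_j(X)\to C(\cC,\pi_j(X)).\]
The last map is the inclusion of the constants, so it is injective. The first group is zero for $j\geq d$. This proves (2).

The group $\pi_1(X')$ is an extension of $\pi_1(X)$ by a quotient of $mV(\Lambda)$. It is finitely generated by Lemma \ref{lem-generation}(2).

Suppose that $X$ has finite $3$-skeleton. The fibration $Y\times_XB\to B$ has fiber $F^\cC$, and the constant maps give a section which is fixed by $mV$. Hence
\[\pi_1(X'\times_XB)=mV(\Lambda)\rtimes E,\]
where $E$ commutes with $mV$ and acts pointwise on $C(\cC,\Lambda)$. This group is the quotient of $mV*(\Lambda\rtimes E)$ by the relations $[mV,E]=1$ and the finitely many relations of Lemma \ref{lem-generation}(2). By Lemma \ref{lem-rips}(2), it is finitely presented. The fibration $X'\times_XB\to X'$ has fiber $F$. So $\pi_1(X')$ is the quotient of this finitely presented group by a homomorphic image of the finitely generated group $\Lambda$. This proves (3).
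\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-KT}]
Attach cells of dimension at least $n+2$ to $X$ so as to kill $\pi_j$ for $j>n$. This changes neither the fundamental group nor the cohomology with local coefficients in degrees at most $n$. Apply Proposition \ref{prop-step} successively $n-1$ times. The last space is aspherical, with finitely generated fundamental group $\Gamma$. The theorem follows by applying Lemma \ref{lem-fibration} at each step.
\end{proof}

\section{Spaces without unitary cohomology and the proof of Theorem \ref{mt-quotient}}\label{sec-final}

\subsection{From $(T_2)$ to $[T_2]$}

\begin{lem}\label{lem-central}
Every finitely presented group $Q$ with property $(T_2)$ is a quotient of a finitely presented group with property $[T_2]$.
\end{lem}
\begin{proof}
Choose integral classes which form a basis of $H^2(Q,\Q)$. They define a finitely presented central extension $\tilde Q$ of $Q$ by a group $Z\cong\Z^k$. Consider its Hochschild--Serre spectral sequence with rational coefficients. We have $H^1(Q)=0$, and $d_2\colon H^1(Z)\to H^2(Q)$ is an isomorphism. By the Leibniz rule, $d_2\colon H^2(Z)\to H^2(Q)\otimes H^1(Z)$ is injective. So $\tilde Q$ has no cohomology in degrees $1$ and $2$ with trivial unitary coefficients. In particular its abelianization is finite, and it has property (T) by Serre's theorem \cite[Theorem 1.7.11]{BHV}.

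If $Z$ acts trivially on $\cH$ and $\cH^Q=0$, the spectral sequence and $(T_2)$ give $H^2(\tilde Q,\cH)=0$. It remains to treat the case $\cH^Z=0$. Let $K$ be a finite presentation complex of $\tilde Q$. By Lemma \ref{lem-laplace}, $\Delta_1$ is invertible, so the coboundaries in $C^2(K,\cH)$ form a closed subspace. Thus $H^2(K,\cH)$ embeds $Z$-equivariantly in $\cH^{c_2}$ and has no non-zero $Z$-invariant elements. The central subgroup $Z$ acts trivially on $H^2(\tilde Q,\cH)\subset H^2(K,\cH)$. Hence $H^2(\tilde Q,\cH)=0$.
\end{proof}

\subsection{Construction of the space}
The first two steps of the next proof follow \cite{FW,HRS}, with the reduced $C^*$-algebra replaced by the complement of the Kazhdan projection.

\begin{prop}\label{prop-space}
Let $Q$ be a finitely presented group with property $[T_2]$. There is a connected CW complex $X$ with finite skeleta and $\pi_1(X)=Q$ which has property $[T_n]$ for all $n$.
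\end{prop}
\begin{proof}
\emph{Step 1.} Let $K$ be the $3$-skeleton of a countable classifying space of $Q$ with one vertex and finite $2$-skeleton. By Lemma \ref{lem-laplace}, we can discard all but finitely many $3$-cells so that $\Delta_1$ and $\Delta_2$ are invertible.

Let $\mathcal A$ be the closure of $\R Q$ in $C^*Q$. By property (T), zero is isolated in the spectrum of $\Delta_0$. The corresponding spectral projection $\mathsf p\in\mathcal A$ is the Kazhdan projection. It is central, $\mathsf p\mathcal A=\R\mathsf p$, and it acts on each representation as the projection onto the invariant vectors.

Let $C_j=\mathcal A^{c_j}$ be the cellular chains of $K$ with coefficients in $\mathcal A$. For $j=0,1,2$ put $h_j:=\partial^*\Delta_j^{-1}\colon C_j\to C_{j+1}$. Here $\Delta_0^{-1}$ means the inverse on $(1-\mathsf p)C_0$, extended by zero. The Laplacians commute with $\partial$ and $\partial^*$, so
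\[\partial h_0=1-\mathsf p,\qquad\partial h_j+h_{j-1}\partial=1,\qquad h_jh_{j-1}=0\qquad(j=1,2).\]
Let $Z_2\subset C_2$ be the submodule of cycles, and define
\[\Psi\colon C_2\oplus C_0\to Z_2\oplus C_1,\qquad\Psi(x,y)=(\partial h_2x,\ \partial x+h_0y).\]
Its restriction to $C_2\oplus(1-\mathsf p)C_0$ is an isomorphism, with inverse $(z,w)\mapsto(z+h_1w,\partial w)$.

\emph{Step 2.} In the formula for $\Psi$, replace $h_0$ and $h_2$ by nearby matrices over $\Q Q$, and multiply the result by a common denominator. The new map $\Psi'$ is defined over $\Z Q$ and still takes values in $Z_2\oplus C_1$. Invertibility is an open condition, so its restriction to $C_2\oplus(1-\mathsf p)C_0$ is still an isomorphism.

Let $K'$ be the wedge of the $2$-skeleton of $K$ with $c_1$ two-spheres. Its module of $2$-chains is $C_2\oplus C_1$. The images of the basis vectors under $\Psi'$ are integral $2$-cycles in the universal cover of $K'$. By the Hurewicz theorem they are represented by maps of spheres. Attach $3$-cells along these maps. We obtain a finite complex $L$ with $\pi_1(L)=Q$, whose chain complex over $\mathcal A$ is
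\[0\to C_2\oplus C_0\xrightarrow{\ \Psi'\ }C_2\oplus C_1\xrightarrow{(\partial,0)}C_1\xrightarrow{\ \partial\ }C_0\to0.\]
After multiplication by $1-\mathsf p$, this is an exact complex of free $(1-\mathsf p)\mathcal A$-modules, so it is contractible. Hence
\begin{equation}\label{eq-L}
H^*(L,\cH)=0\quad\text{whenever }\cH^Q=0.
\end{equation}
After multiplication by $\mathsf p$, it is the real chain complex of $L$. It is exact in degrees $1$ and $2$, and $\mathsf p\Psi'$ has one dimensional kernel. So $L$ has the rational homology of $S^3$.

\emph{Step 3.} Choose $\alpha\in H^3(L,\Z)$ of infinite order, and let $X$ be the homotopy fiber of $\alpha\colon L\to K(\Z,3)$. There is a principal fibration $\mathbb{CP}^\infty\to X\to L$. Hence $\pi_1(X)=Q$, and $X$ has a model with finite skeleta because the base and the fiber do. If $\cH^Q=0$, the Serre spectral sequence with coefficients in $\cH$ vanishes by \eqref{eq-L}. With rational coefficients its second page is $H^*(S^3)\otimes\Q[u]$, and $d_3(u^k)=k\alpha u^{k-1}$. So $X$ is rationally acyclic. Every unitary representation is the sum of a trivial one and one without invariant vectors, and the proposition follows.
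\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{mt-quotient}]
By Lemma \ref{lem-central}, we may assume that $Q$ has property $[T_2]$. Let $X$ be as in Proposition \ref{prop-space}. Theorem \ref{mt-KT} gives a finitely generated group $\Gamma$ and an epimorphism $\Gamma\to Q$ with
\[H^j(\Gamma,\cH)\cong H^j(X,\cH^N)=0,\qquad1\leq j\leq n,\]
for every unitary representation $\cH$. So $\Gamma$ has property $[T_n]$.

For the second statement, attach cells of dimension at least $4$ to $X$ so as to kill $\pi_j$ for $j>2$. The resulting complex has finite $3$-skeleton. Its cohomology in degrees at most $3$ injects into that of $X$, so it has property $[T_3]$. Apply Proposition \ref{prop-step} once, with $d=2$ and $n=3$. We get an aspherical space whose fundamental group is finitely presented and surjects onto $Q$. By Lemma \ref{lem-fibration}, this group has property $[T_3]$.
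\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-three}]
Let $Q$ be a torsion-free cocompact lattice in $\SL_4(\Q_p)$, which exists by \cite{BH}. It acts freely and cocompactly on the building $\mathcal B$, so it is finitely presented. It has property $[T_2]$ by Theorem \ref{thm-garland}. The groups given by Theorem \ref{mt-quotient} act on $\mathcal B$ through $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-waist}]
Keep $Q$ and $\mathcal B$ as above, and let $X$ be as in Proposition \ref{prop-space}. Let $K$ be a finite simplicial complex homotopy equivalent to the $(n+1)$-skeleton of $X$. After subdivision, there is a simplicial map $K\to Q\backslash\mathcal B$ inducing the identity on $Q$. The group $Q$ is infinite and residually finite, so it has subgroups $Q_i$ of unbounded finite index. Let $K_i$ be the corresponding covers.

By Lemma \ref{lem-laplace}, the Laplacians $\Delta_1,\ldots,\Delta_n$ of $K$ are invertible over $C^*Q$. Evaluating them in $\ell^2(Q/Q_i)$ gives (1).

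The cover $K_i$ is the pullback of $Q_i\backslash\mathcal B$. So each fiber of $K_i\to Q_i\backslash\mathcal B$ meets a number of simplices which is bounded independently of $i$. A piecewise linear map in general position from a $3$-complex to $\R^4$ is at most $4$-to-$1$. Composing with such a map gives (2).
\end{proof}

\end{document}
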